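\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cL{\mathcal{L}}
\def\cS{\mathcal{S}}
\def\cW{\mathcal{W}}
\def\fg{\mathfrak{g}}
\def\osp{\mathfrak{osp}}
\def\sq{\mathsf{q}}
\def\one{\mathbf{1}}
\def\id{\mathrm{id}}
\def\End{\mathrm{End}}
\def\Hom{\mathrm{Hom}}
\def\<{\langle}
\def\>{\rangle}

\title[Centralizer algebras and their Bratteli diagrams]{Braided centralizer algebras are determined by their Bratteli diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}

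\begin{document}

\begin{abstract}
Centralizer algebras of tensor spaces $M\otimes N\otimes V^{\otimes k}$ contain images of braid groups, and their modules have bases of paths in a Bratteli diagram. In several multiplicity free cases the diagram is known to dictate the braid matrices. We prove a theorem of this kind for every connected reductive group $G$ and all modules, with or without multiplicities. A semisimple braided monoidal category with the tensor product multiplicities of $G$ is determined by a quadratic form on the weight lattice, and we find exactly which forms occur. For simple $G$, every such category is a twist of the category of modules for a Drinfeld--Jimbo quantum group, for $G$ itself, or for $\osp(1|2n)$. This extends braided reconstruction theorems of Kazhdan--Wenzl and Tuba--Wenzl to all Lie types. The existence of duals is not assumed. The proof recovers weight spaces from one-boundary tensor space, and their tensor product from two-boundary tensor space.
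\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A recurring feature of Schur--Weyl duality is that a centralizer algebra can be rebuilt from very little data. Its irreducible modules have bases of paths in a Bratteli diagram, and the braid relations then force the matrices of the generators. This happens for
\begin{enumerate}
\item the symmetric groups, and the Hecke, Brauer and Birman--Murakami--Wenzl algebras, acting on $V^{\otimes k}$ (see \cite{LR});
\item their affine versions, acting on one-boundary tensor space $M\otimes V^{\otimes k}$ \cite{OR};
\item the two-boundary Hecke algebras, acting on $M\otimes N\otimes V^{\otimes k}$ when $\fg=\mathfrak{gl}_n$ and $M$ and $N$ are indexed by rectangles \cite{Da,DR}.
\end{enumerate}
In the third case, Daugherty \cite[Prop.~5.2, Rem.~5.4]{Da} shows how the paths and their contents constrain the entries of a seminormal representation. She points out that her method depends on $M\otimes N$ being multiplicity free, and she proposes the other classical types as a next step. Multiplicities are a serious obstacle: already for $\mathfrak{sl}_3$, the algebra which acts on the multiplicity spaces of $M\otimes N$ is quite intricate \cite{CPV}.

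We ask whether the Bratteli diagrams still determine the centralizer algebras and their braid actions when the Lie algebra and the modules are arbitrary. To make the question precise we consider all tensor spaces at once. Together they form a braided monoidal category, and their Bratteli diagrams record its tensor product multiplicities. So the problem is to classify the semisimple braided categories with the multiplicities of a given reductive group $G$.

This problem has been studied one family at a time. Kazhdan and Wenzl \cite{KW} solved it for $SL_n$, and did so without assuming a braiding. Tuba and Wenzl \cite{TW} treated the orthogonal and symplectic groups, Copeland \cite{Co} the special orthogonal groups, and Martirosyan and Wenzl \cite{MW} type $G_2$ (see also \cite{MPS}). Those proofs identify the algebras $\End(V^{\otimes k})$ for one small module $V$. To our knowledge there has been no classification for $F_4$, $E_6$, $E_7$, $E_8$, or for spin groups of general rank. The symmetric case is governed by Deligne's theorem \cite{De} and by \cite{KLV}.

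Our main theorem, Theorem \ref{thm:main}, solves the problem for every connected reductive $G$. Let $V_\lambda$ be the simple object with highest weight $\lambda$, and let $\sq(\lambda)$ be the scalar by which the braiding acts on the summand $V_{2\lambda}$ of $V_\lambda\otimes V_\lambda$. We prove that \emph{the function $\sq$ determines the category}, and that the functions which occur are exactly the quadratic forms satisfying two conditions at each simple root. For simple $G$ it follows that, up to rescaling the associator and braiding by a cocycle on the weight lattice modulo the root lattice, the only possibilities are
\begin{enumerate}[(a)]
\item modules for $U_q(\fg)$, where $q$ is not a root of unity;
\item modules for $G$;
\item modules for $\osp(1|2n)$, when $G=SO_{2n+1}$.
\end{enumerate}

Section \ref{sec:categories} states the theorem and constructs the examples. In Section \ref{sec:boundaries} we attach a graded vector space to each object $X$, by taking the limit of the multiplicity spaces of $X\otimes V_\lambda$ as the boundary weight $\lambda$ grows. This limit is modelled on the one used by Kazhdan and Lusztig \cite{KL} to compare affine Lie algebras with quantum groups (see also \cite{NT}). In their setting the associator is known in advance. Here it is unknown, and the main point is to show that nothing is lost in the limit. We do this by joining two boundaries into one, which makes the limit multiplicative, and then counting the summands of $X^{\otimes n}$.

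In Section \ref{sec:generators} we construct Chevalley generators on these vector spaces, using expectation values of intertwiners in the sense of Etingof and Varchenko \cite{EV}. Their relations force the conditions on $\sq$. Section \ref{sec:classification} completes the classification and returns to $M\otimes N\otimes V^{\otimes k}$. Duals are never assumed, so their existence is part of the conclusion; a general result of that kind is due to Etingof and Penneys \cite{EP}.

Two directions remain open. Our proof uses the braiding, so it does not extend the unbraided theorem of \cite{KW}. It also uses arbitrarily large weights, so it does not cover the truncated multiplicities at roots of unity, which are treated in \cite{KW,TW,MW} for their respective types.

\section{Braided categories of type $G$}\label{sec:categories}

\subsection{Preliminaries}
Let $G$ be a connected complex reductive group. Let $P$ be the character lattice of a maximal torus, $P^+$ the set of dominant weights, and $\{\alpha_i\}_{i\in I}$ the simple roots. Put $Q=\sum_i\ZZ\alpha_i$ and $Q^+=\sum_i\ZZ_{\geq0}\alpha_i$, and write $\mu\leq\nu$ if $\nu-\mu\in Q^+$. The function $|\mu|=\sum_{\alpha>0}\<\mu,\alpha^\vee\>$ is positive on $Q^+\setminus\{0\}$. Let $L(\lambda)$ be the irreducible $G$-module of highest weight $\lambda$.

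\begin{defn}
A \emph{braided category of type $G$} is a $\CC$-linear braided monoidal category $\cC$, with objects $V_\lambda$ for $\lambda\in P^+$, such that
\begin{enumerate}
\item every object is a finite direct sum of the $V_\lambda$, and $\dim\Hom(V_\lambda,V_\mu)=\delta_{\lambda\mu}$;
\item $V_0=\one$, and the multiplicity of $V_\nu$ in $V_\lambda\otimes V_\mu$ is that of $L(\nu)$ in $L(\lambda)\otimes L(\mu)$.
\end{enumerate}
Two such categories are \emph{equivalent} if there is a $\CC$-linear braided monoidal equivalence between them which preserves the labels $\lambda$.
\end{defn}

We take $\cC$ to be strict, and write $c_{X,Y}\colon X\otimes Y\to Y\otimes X$ for the braiding. An object $X$ corresponds to a $G$-module with the same multiplicities. Write $\dim X$ for the dimension of that module and $m_X(\mu)$ for the dimension of its $\mu$-weight space. We use three classical facts.
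\begin{enumerate}[(F1)]
\item $V_{\lambda+\mu}$ occurs once in $V_\lambda\otimes V_\mu$, and all other summands are $V_\nu$ with $\nu<\lambda+\mu$.
\item Given $X$, if every $\<\lambda,\alpha_i^\vee\>$ is large enough, then $X\otimes V_\lambda\cong\bigoplus_\mu V_{\lambda+\mu}^{\oplus m_X(\mu)}$.
\item $m_{V_\lambda}(\lambda-j\alpha_i)$ is $1$ for $0\leq j\leq\<\lambda,\alpha_i^\vee\>$, and is $0$ for all other integers $j$.
\end{enumerate}

The next lemma is the familiar fact that the ordinary dimension is the smallest dimension function on the representation ring.

\begin{lemma}\label{lem:growth}
Let $D$ be a function from isomorphism classes of objects of $\cC$ to $\ZZ_{\geq0}$ with
$$D(X\oplus Y)=D(X)+D(Y),\qquad D(X\otimes Y)=D(X)D(Y),\qquad D(\one)=1.$$
Then $D(X)\geq\dim X$ for all $X$.
\end{lemma}
\begin{proof}
Since $\one$ is a summand of $V_\lambda\otimes V_{\lambda'}$ for some $\lambda'$, we have $D(V_\lambda)\geq1$. So $D(X)^n$ is at least the number of simple summands of $X^{\otimes n}$. The highest weight of each summand is a sum of $n$ weights of $X$. By Weyl's dimension formula, the summands have dimension at most $Cn^{\ell}$, where $\ell$ is the number of positive roots and $C$ does not depend on $n$. Hence $D(X)^n\geq(\dim X)^n/(Cn^\ell)$. Take $n$th roots and let $n\to\infty$.
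\end{proof}

\subsection{The quadratic form}
For $\lambda\in P^+$, let $\sq_\cC(\lambda)\in\CC^\times$ be the scalar by which $c_{V_\lambda,V_\lambda}$ acts on the summand $V_{2\lambda}$. Equivalent categories have the same function $\sq_\cC$.

A \emph{quadratic form} on $P$ is a function $\sq(\lambda)=\chi(\lambda,\lambda)$, where $\chi\colon P\times P\to\CC^\times$ is a bicharacter. It is determined by its values on $P^+$. Put
$$b(\lambda,\mu)=\frac{\sq(\lambda+\mu)}{\sq(\lambda)\sq(\mu)}=\chi(\lambda,\mu)\chi(\mu,\lambda)\qquad\text{and}\qquad p_i=\sq(\alpha_i).$$

\begin{defn}
The form $\sq$ is \emph{admissible} if, for each $i\in I$,
\begin{enumerate}[({A}1)]
\item $b(\alpha_i,\lambda)=p_i^{\<\lambda,\alpha_i^\vee\>}$ for all $\lambda\in P$, and
\item either $p_i$ is not a root of unity, or $b(\alpha_i,\lambda)=1$ for all $\lambda\in P$.
\end{enumerate}
\end{defn}

\begin{thm}\label{thm:main}
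For every braided category $\cC$ of type $G$, the function $\sq_\cC$ extends to an admissible quadratic form on $P$. The map $\cC\mapsto\sq_\cC$ is a bijection from equivalence classes of braided categories of type $G$ to admissible quadratic forms on $P$.
\end{thm}

We prove surjectivity now. The rest of the proof occupies Sections \ref{sec:boundaries}--\ref{sec:classification}.

\subsection{Examples}\label{sec:examples}
Let $\sq$ be admissible, and put $a_{ij}=\<\alpha_j,\alpha_i^\vee\>$. On each connected component of the Dynkin diagram, normalize the invariant form so that short roots have squared length $2$. By (A1),
$$p_i^{a_{ij}}=b(\alpha_i,\alpha_j)=p_j^{a_{ji}}.$$
For adjacent vertices one of $a_{ij}$, $a_{ji}$ is $-1$. So on each component $p_i=p^{(\alpha_i,\alpha_i)/2}$ for a single number $p$. If $p$ is a root of unity, then (A2) gives $p^2=b(\alpha_i,\alpha_i)=1$ for short $\alpha_i$. There are thus three kinds of component.
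\begin{enumerate}
\item \emph{Quantum}: $p$ is not a root of unity. Choose $h\in\CC$ with $e^{2h}=p$, put $q=e^h$, and attach to the component its Drinfeld--Jimbo quantum group at $q$.
\item \emph{Classical}: $p=1$. Attach the enveloping algebra of its Lie algebra.
\item \emph{Super}: $p=-1$. By (A1) and (A2), $\<P,\alpha_i^\vee\>\subseteq2\ZZ$ for each short simple root $\alpha_i$. So the component has type $B_n$ with $n\geq1$, and each $\lambda\in P$ restricts to a weight $\sum_j\lambda_j\varepsilon_j$ of $SO_{2n+1}$, with $\lambda_j\in\ZZ$. Attach the enveloping algebra of $\osp(1|2n)$, and give vectors of weight $\lambda$ the parity of $\sum_j\lambda_j$.
\end{enumerate}
We use the following standard results. In all three cases the finite-dimensional weight modules (of type $1$ in the quantum case) are completely reducible, and the simple module of dominant highest weight $\lambda$ has the classical Weyl character. For the quantum case see \cite{APW,Ja}. For the super case, where the character is that of $SO_{2n+1}$, see \cite{Ka,RS}. In the quantum case the $R$-matrix defines a braiding, which acts on the square of a highest weight vector by $e^{h(\lambda,\lambda)}$.

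\begin{prop}\label{prop:existence}
For each admissible $\sq$ there is a braided category $\cC(G,\sq)$ of type $G$ whose quadratic form is $\sq$.
\end{prop}
\begin{proof}
Let $\cC_0$ be the category of finite-dimensional $P$-graded modules for the tensor product of the attached (super)algebras, with Cartan elements and parity acting through the grading. By the results just quoted, it is a braided category of type $G$. Its form $\sq_0$ is the product of the factors $e^{h(\lambda,\lambda)}$ from the quantum components and $(-1)^{\sum_j\lambda_j}$ from the super components. Then $\sq_0(\alpha_i)=p_i$, and $\sq_0$ satisfies (A1). It follows that $\sq/\sq_0$ is constant on cosets of $Q$, so it is a quadratic form on the group $P/Q$.

By a theorem of Eilenberg and Mac Lane, every quadratic form on an abelian group is the trace of an abelian $3$-cocycle \cite[\S3]{JS}. The category $\cC_0$ is graded by $P/Q$. Multiply its associator and braiding by a cocycle with trace $\sq/\sq_0$, and call the result $\cC(G,\sq)$.
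\end{proof}

\begin{example}
For $G_2$, $F_4$ and $E_8$ we have $P=Q$. There is one admissible form for $p=1$, one for each $p$ which is not a root of unity, and no other. For $SL_2$ with fundamental weight $\omega$, a form is admissible exactly when $\sq(\omega)^4$ is $1$ or is not a root of unity. For $SO_3$ the values $p=1$ and $p=-1$ give the modules for $SO_3$ and for $\osp(1|2)$.
\end{example}

\section{One- and two-boundary tensor space}\label{sec:boundaries}

From now on $\cC$ is an arbitrary braided category of type $G$.

\subsection{Cartan maps}
Fix, independently of $\cC$, a basis $\varpi_1,\dots,\varpi_r$ of $P$ with $\<\varpi_a,\alpha_i^\vee\>>0$ for all $a$ and $i$. To obtain one, take a primitive $\varpi_1$ with this property, extend it to a basis, and add a large multiple of $\varpi_1$ to the other elements. Put
$$S=\sum_a\ZZ_{\geq0}\varpi_a\qquad\text{and}\qquad S^\circ=\sum_a\ZZ_{>0}\varpi_a.$$
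Call $\lambda\in S$ \emph{large} if all of its coordinates are large. For fixed $\mu\in P$ and large $\lambda$, we have $\lambda+\mu\in S^\circ$.

A \emph{Cartan system} for $\cC$ consists of a bicharacter $\chi$ on $P$ and morphisms
$$\pi_{\lambda,\eta}\colon V_\lambda\otimes V_\eta\to V_{\lambda+\eta},\qquad\iota_{\lambda,\eta}\colon V_{\lambda+\eta}\to V_\lambda\otimes V_\eta\qquad(\lambda,\eta\in S)$$
with the following properties.
\begin{enumerate}[(C1)]
\item $\pi_{\lambda,\eta}\iota_{\lambda,\eta}=\id$, and both maps are the identity if $\lambda=0$ or $\eta=0$.
\item $\pi_{\lambda+\eta,\zeta}(\pi_{\lambda,\eta}\otimes1)=\pi_{\lambda,\eta+\zeta}(1\otimes\pi_{\eta,\zeta})$, and $(\iota_{\lambda,\eta}\otimes1)\iota_{\lambda+\eta,\zeta}=(1\otimes\iota_{\eta,\zeta})\iota_{\lambda,\eta+\zeta}$.
\item $\pi_{\eta,\lambda}\,c_{V_\lambda,V_\eta}=\chi(\lambda,\eta)\pi_{\lambda,\eta}$, and $c_{V_\lambda,V_\eta}\,\iota_{\lambda,\eta}=\chi(\lambda,\eta)\iota_{\eta,\lambda}$.
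\end{enumerate}

\begin{lemma}\label{lem:cartan}
The category $\cC$ has a Cartan system whose bicharacter depends only on $\sq_\cC$.
\end{lemma}
\begin{proof}
For $\lambda=\sum_an_a\varpi_a\in S$, put $U_\lambda=V_{\varpi_1}^{\otimes n_1}\otimes\cdots\otimes V_{\varpi_r}^{\otimes n_r}$. Fix a nonzero morphism $f_\lambda\colon U_\lambda\to V_\lambda$, equal to the identity when $\lambda$ is $0$ or some $\varpi_a$. Let $B_{\lambda,\eta}\colon U_\lambda\otimes U_\eta\to U_{\lambda+\eta}$ be the positive braid which sorts the factors: a factor $V_{\varpi_a}$ of $U_\lambda$ crosses a factor $V_{\varpi_{a'}}$ of $U_\eta$ once if $a>a'$, and there are no other crossings. By (F1) there is a unique $\pi_{\lambda,\eta}$ with
$$\pi_{\lambda,\eta}(f_\lambda\otimes f_\eta)=f_{\lambda+\eta}B_{\lambda,\eta},$$
and it is nonzero. The two ways of sorting $U_\lambda\otimes U_\eta\otimes U_\zeta$ are positive braids with the same permutation, in which any two strands cross at most once. So they are equal, and the maps $\pi$ are associative. Let $\iota_{\lambda,\eta}$ be the unique section of $\pi_{\lambda,\eta}$. The maps $\iota$ are coassociative, because the triple product also has a unique section.

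By (F1), the first equation of (C3) defines a scalar $\chi(\lambda,\eta)$, and the second equation then follows. The hexagon identities and (C2) show that $\chi$ is multiplicative in each variable, so it extends to $P\times P$. By construction $\chi(\varpi_a,\varpi_{a'})=1$ for $a>a'$, and $\chi(\lambda,\lambda)=\sq_\cC(\lambda)$ for $\lambda\in S$. These conditions determine $\chi$.
\end{proof}

For the rest of this section, fix any Cartan system.

\subsection{The limit of the one-boundary multiplicity spaces}
For an object $X$ and $\mu\in P$, define
$$H^X_\mu(\lambda)=\Hom(V_{\lambda+\mu},X\otimes V_\lambda)\qquad(\lambda,\ \lambda+\mu\in S).$$
For $\eta\in S$, we adjoin a second boundary $V_\eta$ and merge it with the first:
\begin{equation}
t_\eta\colon H^X_\mu(\lambda)\to H^X_\mu(\lambda+\eta),\qquad t_\eta\Phi=(1_X\otimes\pi_{\lambda,\eta})(\Phi\otimes1)\iota_{\lambda+\mu,\eta}.
\end{equation}
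By (C1) and (C2), $t_\zeta t_\eta=t_{\eta+\zeta}$. So we can form the direct limits
$$\cW_0(X)_\mu=\varinjlim_\lambda H^X_\mu(\lambda),\qquad\cW_0(X)=\bigoplus_{\mu\in P}\cW_0(X)_\mu.$$
Write $[\Phi]$ for the class of $\Phi$. Composition with morphisms $X\to X'$ makes $\cW_0$ a linear functor. By (F2),
\begin{equation}\label{eq:upper}
\dim\cW_0(X)_\mu\leq m_X(\mu).
\end{equation}

Now fix objects $X$ and $Y$. For large $\lambda$, decomposing $Y\otimes V_\lambda$ gives an isomorphism
\begin{equation}\label{eq:decomp}
\bigoplus_{\mu+\nu=\kappa}H^X_\mu(\lambda+\nu)\otimes H^Y_\nu(\lambda)\longrightarrow H^{X\otimes Y}_\kappa(\lambda),\qquad\Phi\otimes\Psi\mapsto\Phi\cdot\Psi=(1_X\otimes\Psi)\Phi,
\end{equation}
where $\nu$ runs over the weights of $Y$. Say that an element has \emph{level at most $n$} if it lies in the sum of the terms with $|\nu|\leq n$.

\begin{lemma}\label{lem:leading}
Let $\lambda$ be large, and let $\sigma,\tau\in S$ satisfy $\sigma+\tau=\lambda+\nu$. For $\Phi\in H^X_\mu(\sigma)$ and $\Theta\colon V_\sigma\otimes V_\tau\to Y\otimes V_\lambda$,
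$$(1_X\otimes\Theta)(\Phi\otimes1)\iota_{\sigma+\mu,\tau}\equiv(t_\tau\Phi)\cdot(\Theta\iota_{\sigma,\tau})$$
modulo elements of level less than $|\nu|$.
\end{lemma}
\begin{proof}
Write $\Theta=\Theta\iota_{\sigma,\tau}\pi_{\sigma,\tau}+\Theta(1-\iota_{\sigma,\tau}\pi_{\sigma,\tau})$. The first term gives the right-hand side. By (F1), the second factors through a sum of objects $V_{\lambda+\nu'}$ with $\nu'<\nu$.
\end{proof}

\begin{prop}\label{prop:stable}
We have $\dim\cW_0(X)_\mu=m_X(\mu)$ for all $X$ and $\mu$.
\end{prop}
\begin{proof}
Let $\Phi\in H^X_\mu(\lambda+\nu)$ and $\Psi\in H^Y_\nu(\lambda)$. Lemma \ref{lem:leading}, with $\Theta=(1_Y\otimes\pi_{\lambda,\eta})(\Psi\otimes1)$, gives
$$t_\eta(\Phi\cdot\Psi)\equiv(t_\eta\Phi)\cdot(t_\eta\Psi)$$
modulo lower levels. So $t_\eta$ preserves the finite filtration by level, and acts on its associated graded space by $t_\eta\otimes t_\eta$. Direct limits are exact, so $\cW_0(X\otimes Y)$ has a finite filtration with
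\begin{equation}\label{eq:gr}
\operatorname{gr}\cW_0(X\otimes Y)\cong\cW_0(X)\otimes\cW_0(Y).
\end{equation}
Also $\cW_0(\one)=\CC$, by (C1). Hence Lemma \ref{lem:growth} applies to $D(X)=\dim\cW_0(X)$, and gives $\dim\cW_0(X)\geq\dim X$. Therefore equality holds in \eqref{eq:upper} for every $\mu$.
\end{proof}

\subsection{The tensor product from two boundaries}
The filtration in \eqref{eq:gr} can be split using the braiding. For $\Phi\in H^X_\mu(\lambda)$ and $\Psi\in H^Y_\nu(\eta)$, the map $\Phi\otimes\Psi$ takes values in the two-boundary space $X\otimes V_\lambda\otimes Y\otimes V_\eta$. We braid the two boundaries together and merge them:
\begin{equation}\label{eq:star}
\Phi*\Psi=\chi(\lambda,\nu)^{-1}(1_{X\otimes Y}\otimes\pi_{\lambda,\eta})(1_X\otimes c_{V_\lambda,Y}\otimes1)(\Phi\otimes\Psi)\iota_{\lambda+\mu,\eta+\nu}.
\end{equation}
This is an element of $H^{X\otimes Y}_{\mu+\nu}(\lambda+\eta)$. Let $\mathrm{Vec}_P$ be the category of finite-dimensional $P$-graded vector spaces, with its usual associator.

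\begin{prop}\label{prop:monoidal}
The product $*$ induces isomorphisms $\cW_0(X)\otimes\cW_0(Y)\to\cW_0(X\otimes Y)$, which make $\cW_0\colon\cC\to\mathrm{Vec}_P$ a monoidal functor.
\end{prop}
\begin{proof}
For $\zeta\in S$ put
$$\Theta_\zeta(\Psi)=\chi(\zeta,\nu)^{-1}(1_Y\otimes\pi_{\zeta,\eta})(c_{V_\zeta,Y}\otimes1)(1\otimes\Psi)\colon V_\zeta\otimes V_{\eta+\nu}\to Y\otimes V_{\zeta+\eta},$$
so that $\Phi*\Psi=(1_X\otimes\Theta_\lambda(\Psi))(\Phi\otimes1)\iota_{\lambda+\mu,\eta+\nu}$.

\smallskip\noindent\textbf{Claim 1:} $\Theta_\zeta(\Psi)\iota_{\zeta,\eta+\nu}=t_\zeta\Psi$.

By (C3), $\pi_{\zeta,\eta}=\chi(\zeta,\eta)^{-1}\pi_{\eta,\zeta}c_{V_\zeta,V_\eta}$. By the hexagon identity and naturality,
$$(1_Y\otimes c_{V_\zeta,V_\eta})(c_{V_\zeta,Y}\otimes1)(1\otimes\Psi)=(\Psi\otimes1)c_{V_\zeta,V_{\eta+\nu}}.$$
By (C3) again, $c_{V_\zeta,V_{\eta+\nu}}\iota_{\zeta,\eta+\nu}=\chi(\zeta,\eta+\nu)\iota_{\eta+\nu,\zeta}$. The three values of $\chi$ cancel.

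\smallskip\noindent\textbf{Claim 2:} $(t_\zeta\Phi)*\Psi=\Phi*(t_\zeta\Psi)=t_\zeta(\Phi*\Psi)$.

In $(t_\zeta\Phi)*\Psi$, move $\pi_{\lambda,\zeta}$ through the braiding by naturality, and reassociate using (C2). The result is $\Phi*(\Theta_\zeta(\Psi)\iota_{\zeta,\eta+\nu})$, so Claim 1 gives the first equality. The second follows from (C1) and (C2). Thus $*$ passes to the limit. It is natural in $X$ and $Y$, and the class of $\id_\one$ is a unit for it.

\smallskip\noindent\textbf{Claim 3:} The product is associative.

Let $\Xi\in H^Z_\xi(\zeta)$. Both $(\Phi*\Psi)*\Xi$ and $\Phi*(\Psi*\Xi)$ are obtained as follows. Apply the triple $\iota$, then $\Phi\otimes\Psi\otimes\Xi$, then braid $V_\eta$ past $Z$ and $V_\lambda$ past $Y\otimes Z$, and then apply the triple $\pi$. In both cases the scalar factor is $\chi(\lambda,\nu+\xi)^{-1}\chi(\eta,\xi)^{-1}$.

\smallskip\noindent\textbf{Claim 4:} The product is bijective.

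For large $\lambda$ and $\eta$, Lemma \ref{lem:leading} and Claim 1 give
$$\Phi*\Psi\equiv(t_{\eta+\nu}\Phi)\cdot(t_\lambda\Psi)$$
modulo lower levels. So the product respects the filtrations by $|\nu|$, and it induces the isomorphism \eqref{eq:gr} on associated graded spaces.
\end{proof}

\subsection{Highest weight vectors and the braiding}
For a monoidal functor $\cW\colon\cC\to\mathrm{Vec}_P$, we identify $\cW(X\otimes Y)$ with $\cW(X)\otimes\cW(Y)$, and write $f$ in place of $\cW(f)$.

\begin{defn}
A \emph{weight functor} is a linear monoidal functor $\cW\colon\cC\to\mathrm{Vec}_P$, together with nonzero vectors $v_\lambda\in\cW(V_\lambda)_\lambda$ for $\lambda\in S$, such that
\begin{enumerate}[(W1)]
\item $\dim\cW(X)_\mu=m_X(\mu)$;
\item $v_0=1$ and $\iota_{\lambda,\eta}v_{\lambda+\eta}=v_\lambda\otimes v_\eta$;
\item for $x\in\cW(X)_\mu$ and $y\in\cW(Y)_\nu$,
$$c_{X,Y}(x\otimes y)\in\chi(\mu,\nu)\,y\otimes x+\bigoplus_{\beta\in Q^+\setminus\{0\}}\cW(Y)_{\nu+\beta}\otimes\cW(X)_{\mu-\beta}.$$
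\end{enumerate}
\end{defn}

Let $v_\lambda^*$ be the functional on $\cW(V_\lambda)$ which is $1$ on $v_\lambda$ and $0$ on the other weight spaces. By (W2) and (C1),
\begin{equation}\label{eq:covectors}
v_{\lambda+\eta}^*\pi_{\lambda,\eta}=v_\lambda^*\otimes v_\eta^*\qquad\text{and}\qquad(v_\lambda^*\otimes v_\eta^*)\iota_{\lambda,\eta}=v_{\lambda+\eta}^*.
\end{equation}
By (W3), for $w\in\cW(V_\lambda)$ and $y\in\cW(Y)_\nu$,
\begin{equation}\label{eq:clean}
(1\otimes v_\lambda^*)c_{V_\lambda,Y}(w\otimes y)=\chi(\lambda,\nu)\,v_\lambda^*(w)\,y.
\end{equation}

\begin{thm}\label{thm:weight}
The functor $\cW_0$ is a weight functor, where $v_\lambda$ is the class of $\id_{V_\lambda}\in H^{V_\lambda}_\lambda(0)$.
\end{thm}
\begin{proof}
Property (W1) is Proposition \ref{prop:stable}. Since $t_\eta\id_{V_\lambda}=\iota_{\lambda,\eta}\neq0$ for all $\eta$, we have $v_\lambda\neq0$. Since $\id_{V_\lambda}*\id_{V_\eta}=\iota_{\lambda,\eta}$, property (W2) holds. It remains to prove (W3). First observe that, by (F1),
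\begin{equation}\label{eq:pipsi}
\pi_{\lambda,\zeta}\Psi=v_\lambda^*[\Psi]\cdot\id\qquad\text{for }\Psi\in H^{V_\lambda}_\nu(\zeta),
\end{equation}
where both sides are zero unless $\nu=\lambda$.

\smallskip\noindent\textbf{Claim 1:} For $\Xi\in H^{X\otimes V_\lambda}_\kappa(\eta)$, we have $(1\otimes v_\lambda^*)[\Xi]=[(1_X\otimes\pi_{\lambda,\eta})\Xi]$.

By (C2), the right-hand side depends only on $[\Xi]$. So it suffices to check the claim on products $\Phi*\Psi$, with $\Phi\in H^X_\mu(\eta)$ and $\Psi\in H^{V_\lambda}_\nu(\zeta)$. By (C2), (C3) and \eqref{eq:pipsi},
\begin{align*}
(1_X\otimes\pi_{\lambda,\eta+\zeta})(\Phi*\Psi)&=\chi(\eta,\lambda-\nu)(1_X\otimes\pi_{\eta,\lambda+\zeta})(\Phi\otimes\pi_{\lambda,\zeta}\Psi)\iota_{\eta+\mu,\zeta+\nu}\\
&=v_\lambda^*[\Psi]\cdot t_{\lambda+\zeta}\Phi.
\end{align*}

\smallskip\noindent\textbf{Claim 2:} Equation \eqref{eq:clean} holds for $\cW_0$.

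Let $w=[\Phi]$ and $y=[\Psi]$, with $\Phi\in H^{V_\lambda}_\mu(\eta)$ and $\Psi\in H^Y_\nu(\zeta)$. By Claim 1, the left-hand side of \eqref{eq:clean} is the class of
\begin{align*}
(1_Y\otimes\pi_{\lambda,\eta+\zeta})(c_{V_\lambda,Y}\otimes1)(\Phi*\Psi)&=\chi(\lambda,\nu)\,\Theta_{\lambda+\eta}(\Psi)\,(\pi_{\lambda,\eta}\Phi\otimes1)\iota_{\eta+\mu,\zeta+\nu}\\
&=\chi(\lambda,\nu)\,v_\lambda^*(w)\,t_{\lambda+\eta}\Psi.
\end{align*}
The first equality uses the hexagon identity, naturality and (C2). The second uses \eqref{eq:pipsi} and Claim 1 in the proof of Proposition \ref{prop:monoidal}.

\smallskip
Now let $x=[\Phi]$ with $\Phi\in H^X_\mu(\lambda)$, and let $y\in\cW_0(Y)_\nu$. Claim 1 with $\eta=0$ gives $x=(1\otimes v_\lambda^*)\Phi v_{\lambda+\mu}$. By naturality,
$$(c_{X,Y}\otimes1)(1\otimes c_{V_\lambda,Y})(\Phi v_{\lambda+\mu}\otimes y)=(1\otimes\Phi)c_{V_{\lambda+\mu},Y}(v_{\lambda+\mu}\otimes y).$$
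Apply $v_\lambda^*$ to the last factor. By Claim 2 the left-hand side becomes $\chi(\lambda,\nu)c_{X,Y}(x\otimes y)$. By Claim 2 and (W1),
$$c_{V_{\lambda+\mu},Y}(v_{\lambda+\mu}\otimes y)\in\chi(\lambda+\mu,\nu)\,y\otimes v_{\lambda+\mu}+\bigoplus_{\beta\in Q^+\setminus\{0\}}\cW_0(Y)_{\nu+\beta}\otimes\cW_0(V_{\lambda+\mu})_{\lambda+\mu-\beta}.$$
The map $(1\otimes v_\lambda^*)\Phi$ lowers weights by $\lambda$, so (W3) follows.
\end{proof}

\begin{cor}\label{cor:form}
We have $\sq_\cC(\lambda)=\chi(\lambda,\lambda)$ for all $\lambda\in P^+$.
\end{cor}
\begin{proof}
The line of weight $2\lambda$ in $\cW_0(V_\lambda\otimes V_\lambda)$ lies in the summand $V_{2\lambda}$. By (W3), the braiding acts on it by $\chi(\lambda,\lambda)$.
\end{proof}

\section{The action of the Chevalley generators}\label{sec:generators}

In this section $\cW$ is any weight functor. We need this generality because the raising operators will be obtained from the lowering operators of the dual functor.

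\subsection{Expectation values}
For $\Phi\in H^X_\mu(\lambda)$, define
$$\widehat\Phi=(1\otimes v_\lambda^*)\Phi\colon\cW(V_{\lambda+\mu})\to\cW(X)\qquad\text{and}\qquad\<\Phi\>=\widehat\Phi\,v_{\lambda+\mu}\in\cW(X)_\mu.$$
Put $r_{\lambda,\eta}=(1\otimes v_\eta^*)\iota_{\lambda,\eta}\colon\cW(V_{\lambda+\eta})\to\cW(V_\lambda)$. By \eqref{eq:covectors} and (C2),
\begin{equation}\label{eq:hat-t}
\widehat{t_\eta\Phi}=\widehat\Phi\,r_{\lambda+\mu,\eta}\qquad\text{and}\qquad r_{\lambda,\eta+\zeta}=r_{\lambda,\eta}\,r_{\lambda+\eta,\zeta}.
\end{equation}
For $\Psi\in H^Y_\nu(\eta)$, equations \eqref{eq:star}, \eqref{eq:covectors} and \eqref{eq:clean} give
\begin{equation}\label{eq:hat-star}
\widehat{\Phi*\Psi}=(\widehat\Phi\otimes\widehat\Psi\,\Omega)\,\iota_{\lambda+\mu,\eta+\nu},
\end{equation}
where $\Omega$ acts on $\cW(V_{\eta+\nu})_{\eta+\nu-\beta}$ by $\chi(\lambda,\beta)^{-1}$.

\begin{lemma}\label{lem:expectation}
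The rule $[\Phi]\mapsto\<\Phi\>$ is an isomorphism $\cW_0\to\cW$ of monoidal functors. In particular, for large $\lambda$ every element of $\cW(X)_\mu$ is $\<\Phi\>$ for some $\Phi\in H^X_\mu(\lambda)$.
\end{lemma}
\begin{proof}
By \eqref{eq:hat-t}, \eqref{eq:hat-star} and (W2), we have $\<t_\eta\Phi\>=\<\Phi\>$ and $\<\Phi*\Psi\>=\<\Phi\>\otimes\<\Psi\>$. So the rule is a monoidal natural transformation. The dimension of its image on $X$ satisfies the hypotheses of Lemma \ref{lem:growth}, and is therefore at least $\dim X$. By (W1) and Proposition \ref{prop:stable}, the transformation is bijective.
\end{proof}

\subsection{Lowering and raising operators}

\begin{prop}\label{prop:EF}
For each $i\in I$ there are operators $E_i$ and $F_i$ on $\cW(X)$, natural in $X$ and of degrees $\alpha_i$ and $-\alpha_i$, such that for $x\in\cW(X)_\mu$ and $y\in\cW(Y)$,
\begin{equation}\label{eq:leibniz}
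\begin{aligned}
E_i(x\otimes y)&=E_ix\otimes y+\chi(\alpha_i,\mu)\,x\otimes E_iy,\\
F_i(x\otimes y)&=F_ix\otimes y+\chi(\mu,\alpha_i)\,x\otimes F_iy.
\end{aligned}
\end{equation}
Moreover, $E_iF_iv_\lambda\neq0$ for all $\lambda\in S^\circ$.
\end{prop}
\begin{proof}
Write $\alpha=\alpha_i$. For $\lambda\in S^\circ$, the space $\ell_\lambda=\cW(V_\lambda)_{\lambda-\alpha}$ is a line, by (F3).

\smallskip\noindent\textbf{Part 1: There are nonzero $u_\lambda\in\ell_\lambda$, for $\lambda\in S^\circ$, with}
\begin{equation}\label{eq:u}
r_{\lambda,\eta}u_{\lambda+\eta}=u_\lambda\quad(\eta\in S),\qquad\iota_{\lambda,\eta}u_{\lambda+\eta}=u_\lambda\otimes v_\eta+\chi(\lambda,\alpha)\,v_\lambda\otimes u_\eta\quad(\eta\in S^\circ).
\end{equation}

Let $\lambda,\eta\in S^\circ$ and $u\in\ell_{\lambda+\eta}$. Since $\alpha$ is simple,
$$\iota_{\lambda,\eta}u=r_{\lambda,\eta}u\otimes v_\eta+v_\lambda\otimes u'$$
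for some $u'\in\ell_\eta$. Apply $(1\otimes v_\lambda^*)c_{V_\lambda,V_\eta}$. By (C3) the left-hand side becomes $\chi(\lambda,\eta)r_{\eta,\lambda}u$. By \eqref{eq:clean} the right-hand side becomes $\chi(\lambda,\eta-\alpha)u'$. Hence
\begin{equation}\label{eq:iota-u}
\iota_{\lambda,\eta}u=r_{\lambda,\eta}u\otimes v_\eta+\chi(\lambda,\alpha)\,v_\lambda\otimes r_{\eta,\lambda}u.
\end{equation}
Take $\eta=\lambda$. Since $\iota_{\lambda,\lambda}$ is injective, $r_{\lambda,\lambda}$ maps $\ell_{2\lambda}$ isomorphically onto $\ell_\lambda$. By \eqref{eq:hat-t}, the map
$$r_{\lambda,(2^n-1)\lambda}=r_{\lambda,\lambda}\,r_{2\lambda,2\lambda}\cdots r_{2^{n-1}\lambda,2^{n-1}\lambda}$$
is then nonzero on $\ell_{2^n\lambda}$. Given $\eta\in S$, we can write $(2^n-1)\lambda=\eta+\zeta$ with $\zeta\in S$ for large $n$. So $r_{\lambda,\eta}\colon\ell_{\lambda+\eta}\to\ell_\lambda$ is an isomorphism too.

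Thus the lines $\ell_\lambda$ form an inverse system of isomorphisms over the directed set $S^\circ$. Let $(u_\lambda)$ be a nonzero element of its limit. Then \eqref{eq:u} follows from \eqref{eq:iota-u}.

\smallskip\noindent\textbf{Part 2: The operator $F_i$.}
For $\Phi\in H^X_\mu(\lambda)$ with $\lambda+\mu\in S^\circ$, put
$$F_i\<\Phi\>=\widehat\Phi\,u_{\lambda+\mu}.$$
By \eqref{eq:hat-t} and \eqref{eq:u}, the right-hand side depends only on $[\Phi]$. By Lemma \ref{lem:expectation}, this defines a natural operator of degree $-\alpha$. Taking $\Phi=\id_{V_\lambda}$ gives $F_iv_\lambda=u_\lambda\neq0$ for $\lambda\in S^\circ$. Let $x=\<\Phi\>$ and $y=\<\Psi\>$, with $\Phi\in H^X_\mu(\lambda)$, $\Psi\in H^Y_\nu(\eta)$ and $\lambda,\eta$ large. By \eqref{eq:hat-star} and \eqref{eq:u},
$$F_i(x\otimes y)=\widehat{\Phi*\Psi}\,u_{\lambda+\eta+\mu+\nu}=F_ix\otimes y+\chi(\lambda+\mu,\alpha)\chi(\lambda,\alpha)^{-1}x\otimes F_iy.$$
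This is the second formula in \eqref{eq:leibniz}.

\smallskip\noindent\textbf{Part 3: The operator $E_i$.}
The opposite category $\cC^{\mathrm{op}}$, with the same tensor product, is a braided category of type $G$. Its braiding $X\otimes Y\to Y\otimes X$ is the morphism $c_{Y,X}$ of $\cC$. Exchanging $\pi$ with $\iota$ gives a Cartan system for $\cC^{\mathrm{op}}$, with bicharacter $\chi'(\mu,\nu)=\chi(\nu,\mu)$.

The functor $X\mapsto\cW(X)^*$, with $(\cW(X)_\mu)^*$ in degree $\mu$ and with the vectors $v_\lambda^*$, is a weight functor on $\cC^{\mathrm{op}}$. Indeed, (W2) is \eqref{eq:covectors}, and (W3) is the transpose of (W3) for $c_{Y,X}$. Apply Parts 1 and 2 to this functor, and let $E_i$ be the transpose of the resulting lowering operator. Then $E_i$ is natural, has degree $\alpha$, and satisf ies the first formula in \eqref{eq:leibniz}. Also $v_\lambda^*E_i\neq0$ for $\lambda\in S^\circ$. So $E_i$ is nonzero on the line $\ell_\lambda$, which is spanned by $F_iv_\lambda$.
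\end{proof}

\subsection{The relations}
Put $\sq(\lambda)=\chi(\lambda,\lambda)$, and define $b$ and $p_i$ as in Section \ref{sec:categories}. Let
$$d_i(\mu)=\begin{cases}1-p_i^{\<\mu,\alpha_i^\vee\>}&\text{if $p_i$ is not a root of unity,}\\ \<\mu,\alpha_i^\vee\>&\text{otherwise.}\end{cases}$$

\begin{thm}\label{thm:relations}
The form $\sq$ is admissible. After multiplying each $E_i$ by a nonzero constant, we have on every $\cW(X)_\mu$
\begin{equation}\label{eq:relations}
E_iF_j-\chi(\alpha_i,\alpha_j)^{-1}F_jE_i=\delta_{ij}\,d_i(\mu).
\end{equation}
\end{thm}
\begin{proof}
Let $D_{ij}$ be the left-hand side of \eqref{eq:relations}. Expand $D_{ij}(x\otimes y)$ by \eqref{eq:leibniz}. The terms $E_ix\otimes F_jy$ and $F_jx\otimes E_iy$ cancel, leaving
\begin{equation}\label{eq:D}
D_{ij}(x\otimes y)=D_{ij}x\otimes y+\chi(\alpha_i,\mu)\chi(\mu,\alpha_j)\,x\otimes D_{ij}y.
\end{equation}

\smallskip\noindent\textbf{Claim 1:} $D_{ij}=0$ for $i\neq j$. The operator $D_{ii}$ acts on $\cW(X)_\mu$ by a scalar $d(\mu)$ which does not depend on $X$.

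Write $x\in\cW(X)_\mu$ as $\<\Phi\>$, with $\Phi\in H^X_\mu(\lambda)$ and $\lambda$ large. By naturality, $\Phi D_{ij}v_{\lambda+\mu}=D_{ij}\Phi v_{\lambda+\mu}$. We apply $1\otimes v_\lambda^*$ to this equation and use \eqref{eq:D}.

If $i\neq j$, then $D_{ij}$ has degree $\alpha_i-\alpha_j$, which lies in neither $Q^+$ nor $-Q^+$. So $D_{ij}v_{\lambda+\mu}=0$ and $v_\lambda^*D_{ij}=0$, and we obtain $D_{ij}x=0$.

If $i=j$, define $n(\lambda)$ by $D_{ii}v_\lambda=n(\lambda)v_\lambda$. Then $v_\lambda^*D_{ii}=n(\lambda)v_\lambda^*$, and we obtain
$$D_{ii}x=\big(n(\lambda+\mu)-b(\alpha_i,\mu)n(\lambda)\big)x.$$
For any two objects we may use the same large $\lambda$, so the scalar does not depend on $X$. This proves Claim 1.

\smallskip
Fix $i$, and write $\alpha=\alpha_i$ and $p=p_i$. Every $\mu\in P$ is a weight of some object, so $d$ is defined on all of $P$. By \eqref{eq:D} and Proposition \ref{prop:EF},
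\begin{equation}\label{eq:cocycle}
d(\mu+\nu)=d(\mu)+b(\alpha,\mu)d(\nu),\qquad\text{and}\qquad d(\lambda)\neq0\ \text{ for }\lambda\in S^\circ.
\end{equation}

\smallskip\noindent\textbf{Claim 2:} For $\lambda\in P^+$ and $N=\<\lambda,\alpha^\vee\>$,
\begin{equation}\label{eq:trace}
\sum_{j=0}^Np^j\,d(\lambda-j\alpha)=0.
\end{equation}

Let $\tau_j$ be the trace of $E_iF_i$ on $\cW(V_\lambda)_{\lambda-j\alpha}$. The trace of $F_iE_i$ on the same space is $\tau_{j-1}$. By (F3) we have $\tau_{-1}=\tau_N=0$, and
$$\tau_j-p^{-1}\tau_{j-1}=d(\lambda-j\alpha)\qquad\text{for }0\leq j\leq N.$$
Multiply by $p^j$ and sum over $j$. This proves Claim 2.

\smallskip\noindent\textbf{Case 1: the character $b(\alpha,\cdot)$ is nontrivial.}
Exchanging $\mu$ and $\nu$ in \eqref{eq:cocycle} gives
$$d(\mu)(1-b(\alpha,\nu))=d(\nu)(1-b(\alpha,\mu)).$$
So $d(\mu)=C(1-b(\alpha,\mu))$ for a constant $C\neq0$. Since $b(\alpha,\alpha)=p^2$, equation \eqref{eq:trace} becomes
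$$(1+p+\cdots+p^N)\big(1-b(\alpha,\lambda)p^{-N}\big)=0.$$
Suppose that $p$ is a root of unity of order $m\geq1$, and take $\lambda\in mS^\circ$. Then $m$ divides $N$, so the first factor is nonzero. Hence $b(\alpha,\lambda)=p^N=1$ and $d(\lambda)=0$, contrary to \eqref{eq:cocycle}. So $p$ is not a root of unity, and the first factor never vanishes. It follows that $b(\alpha,\lambda)=p^{\<\lambda,\alpha^\vee\>}$ for all $\lambda\in P^+$, and hence for all $\lambda\in P$. Thus (A1) and (A2) hold, and $d=Cd_i$.

\smallskip\noindent\textbf{Case 2: the character $b(\alpha,\cdot)$ is trivial.}
Then (A2) holds, $p^2=1$, and $d$ is additive. For either sign of $p$, equation \eqref{eq:trace} with $N$ even gives $d(\lambda)=\frac12Nd(\alpha)$. Applying this to $2P^+$ shows that $d(\mu)=\frac12d(\alpha)\<\mu,\alpha^\vee\>$ for all $\mu$. By \eqref{eq:cocycle}, $d(\alpha)\neq0$, so $d$ is a nonzero multiple of $d_i$.

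If $p=-1$ and $N$ is odd, the sum in \eqref{eq:trace} is $\frac12(N+1)d(\alpha)\neq0$, which is impossible. So $p^{\<\lambda,\alpha^\vee\>}=1$ for all $\lambda$, and (A1) holds.
\end{proof}

\section{Classification and seminormal representations}\label{sec:classification}

\subsection{Highest weight modules}
Let $\chi$ be a bicharacter whose quadratic form is admissible. A \emph{$\chi$-module} is a finite-dimensional $P$-graded vector space with operators $E_i$ and $F_i$, of degrees $\pm\alpha_i$, satisfying \eqref{eq:relations}. Morphisms and submodules are graded. The functions $d_i$ satisfy the first equation in \eqref{eq:cocycle}. So \eqref{eq:D} shows that \eqref{eq:leibniz} defines a tensor product of $\chi$-modules, and the $\chi$-modules form a monoidal category with the usual associator.

\begin{lemma}\label{lem:simple}
For $\lambda\in P^+$ there is a simple $\chi$-module $L_\chi(\lambda)$, with the same character as $L(\lambda)$, which is a quotient of every $\chi$-module generated by a nonzero vector of degree $\lambda$ killed by all $E_i$.
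\end{lemma}
\begin{proof}
We rescale the generators to reach the standard relations. On a quantum component put $q_i=q^{(\alpha_i,\alpha_i)/2}$, so that $q_i^2=p_i$. On the other components put $q_i=1$. For $i\neq j$, the number $s_{ij}=q_i^{a_{ij}}$ is symmetric in $i$ and $j$, and $s_{ij}^2=b(\alpha_i,\alpha_j)$.

Order $I$. The simple roots are linearly independent and $\CC^\times$ is divisible, so there are characters $g_j$ of $P$ with
$$g_j(\alpha_i)=\chi(\alpha_i,\alpha_j)s_{ij}^{-1}\ \text{ for }i<j,\qquad g_j(\alpha_i)=1\ \text{ for }i\geq j.$$
Put $g_j'(\mu)=q_j^{-\<\mu,\alpha_j^\vee\>}g_j(\mu)^{-1}$. Then $g_i(\alpha_j)g_j'(\alpha_i)$ equals $\chi(\alpha_i,\alpha_j)^{-1}$ for $i\neq j$, and equals $q_i^{-2}$ for $i=j$.

On vectors of degree $\mu$, define $e_i=g_i(\mu)E_i$ and $f_i=g_i'(\mu)F_i$. With $N=\<\mu,\alpha_i^\vee\>$, the relations \eqref{eq:relations} are equivalent to $e_if_j=f_je_i$ for $i\neq j$, together with
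$$\begin{cases}e_if_i-f_ie_i=q_i^{-N}-q_i^N&\text{if $p_i$ is not a root of unity,}\\ e_if_i-f_ie_i=N&\text{if }p_i=1,\\ e_if_i+f_ie_i=N&\text{if }p_i=-1.\end{cases}$$
Up to constants, these are the Chevalley relations in the ordinary tensor product of the algebras attached to the components in Section \ref{sec:examples}. The tensor product of their simple modules of highest weight $\lambda$ is therefore a simple $\chi$-module $L_\chi(\lambda)$, with the stated character.

Finally, consider the universal module for the relations \eqref{eq:relations}, possibly of infinite dimension, generated by a vector of degree $\lambda$ killed by all $E_i$. It is spanned by monomials in the $F_i$ applied to the generator, so its component of degree $\lambda$ is a line. It therefore has a unique maximal graded submodule, and its simple quotient is $L_\chi(\lambda)$.
\end{proof}

\subsection{Proof of the classification}

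\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\cC$ be a braided category of type $G$. Choose the Cartan system of Lemma \ref{lem:cartan}, and let $\cW=\cW_0$. By Corollary \ref{cor:form} and Theorem \ref{thm:relations}, $\sq_\cC$ extends to the admissible form $\chi(\lambda,\lambda)$. Every admissible form occurs, by Proposition \ref{prop:existence}. It remains to show that $\sq_\cC$ determines $\cC$. Since $\sq_\cC$ determines $\chi$, it is enough to recover $\cC$ from $\chi$.

\smallskip\noindent\textbf{Part 1: The monoidal structure.}
By Proposition \ref{prop:EF} and Theorem \ref{thm:relations}, $\cW$ is a monoidal functor from $\cC$ to $\chi$-modules. For $\lambda\in P^+$, a vector of degree $\lambda$ in $\cW(V_\lambda)$ is killed by all $E_i$. So $L_\chi(\lambda)$ is a subquotient of $\cW(V_\lambda)$, by Lemma \ref{lem:simple}. The two modules have the same dimension, by (W1), and so
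$$\cW(V_\lambda)\cong L_\chi(\lambda).$$
These modules are simple and pairwise nonisomorphic. Hence $\cW$ is a monoidal equivalence from $\cC$ to the full subcategory $\cS_\chi$ of direct sums of the $L_\chi(\lambda)$. This subcategory depends only on $\chi$.

\smallskip\noindent\textbf{Part 2: The braiding.}
Transport the braiding of $\cC$ to $\cS_\chi$. Let $X$ be in $\cS_\chi$, and let $v$ be a highest weight vector of $L_\chi(\lambda)$. By (W3),
$$c_{X,L_\chi(\lambda)}(x\otimes v)=\chi(\mu,\lambda)\,v\otimes x\qquad\text{for }x\in X_\mu.$$
By \eqref{eq:leibniz},
$$x\otimes F_iy=\chi(\mu,\alpha_i)^{-1}\big(F_i(x\otimes y)-F_ix\otimes y\big),$$
so the vectors $x\otimes v$ generate the $\chi$-module $X\otimes L_\chi(\lambda)$. The braiding is a morphism of $\chi$-modules, and is therefore determined by $\chi$.
\end{proof}

\subsection{Bratteli diagrams and two-boundary braids}
We finish by translating the theorem back to tensor space. Let $M$, $N$ and $V$ be simple objects of $\cC$, with highest weights $\lambda_M$, $\lambda_N$ and $\lambda_V$. The two-boundary braid group $\cB_k$ consists of the braids on $k+2$ strands whose permutations fix the first two strands. It acts on $M\otimes N\otimes V^{\otimes k}$, and so on the simple modules
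$$\cL^\nu=\Hom(V_\nu,M\otimes N\otimes V^{\otimes k})$$
of the centralizer algebra $\End_\cC(M\otimes N\otimes V^{\otimes k})$. Decomposing one tensor factor at a time gives $\cL^\nu=\bigoplus_T\cL_T$. Here $T=(T^{(0)},\dots,T^{(k)}=\nu)$ runs over the sequences of dominant weights, and
$$\cL_T=\Hom(V_{T^{(0)}},M\otimes N)\otimes\bigotimes_{j=1}^k\Hom(V_{T^{(j)}},V_{T^{(j-1)}}\otimes V).$$
A basis of $\cL_T$ is indexed by the paths through these vertices in the Bratteli diagram, which may have multiple edges.

Let $Z_0$ be the double braiding of $M$ with $N$. For $j\geq1$, let $Z_j$ be the double braiding of $M\otimes N\otimes V^{\otimes(j-1)}$ with the $j$th factor $V$. These are the multiplicative analogues of the elements $z_j$ of \cite{Da}. When $\lambda+\mu-\nu=\sum_in_i\alpha_i$, put
$$\theta(\lambda,\mu;\nu)=\frac{\sq(\nu)}{\sq(\lambda)\sq(\mu)}\prod_{i\in I}p_i^{-n_i}.$$

\begin{cor}\label{cor:tower}
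Let $\cC$ be any braided category of type $G$, with quadratic form $\sq$, and let $M$, $N$ and $V$ be any simple objects.
\begin{enumerate}
\item Up to isomorphism, the tower of algebras $\End_\cC(M\otimes N\otimes V^{\otimes k})$, together with the images of the groups $\cB_k$, depends only on $\sq$ and on the highest weights of $M$, $N$ and $V$.
\item On $\cL_T$, the element $Z_0$ acts by $\theta(\lambda_M,\lambda_N;T^{(0)})$, and $Z_j$ acts by $\theta(T^{(j-1)},\lambda_V;T^{(j)})$.
\item If $G$ is simple, then up to a character of $\cB_k$ the representation $\cL^\nu$ is the corresponding multiplicity space for $U_q(\fg)$ with $q$ not a root of unity, for $G$, or, when $G=SO_{2n+1}$, for $\osp(1|2n)$.
\end{enumerate}
\end{cor}
\begin{proof}
By Theorem \ref{thm:main} we may take $\cC=\cC(G,\sq)$, which proves (1). On simple objects, the associator and braiding of $\cC(G,\sq)$ differ from those of $\cC_0$ by scalars depending only on classes in $P/Q$. This proves (3).

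For (2), consider the double braiding on a summand $V_\nu$ of $V_\lambda\otimes V_\mu$. A quantum component contributes the factor
$$q^{(\nu,\nu+2\rho)-(\lambda,\lambda+2\rho)-(\mu,\mu+2\rho)},$$
where $\rho$ is half the sum of its positive roots (see \cite[\S2]{LR}). Since $q^{2(\rho,\alpha_i)}=p_i$, this is its contribution to $\theta$. Classical and super components contribute $1$ to both the double braiding and $\theta$. The twist multiplies both by the polarization of $\sq/\sq_0$ at $(\lambda,\mu)$. Now (2) follows from naturality of the braiding.
\end{proof}

\begin{remark}
For $G=GL_n$ and $\sq(\lambda)=q^{\sum_j\lambda_j^2}$, suppose that $\nu$ is obtained by adding a box of content $c$ to $\lambda$. Then $\theta(\lambda,\varepsilon_1;\nu)=q^{2c}$. So the contents used in \cite{Da,DR} are the special case of (2) for the standard representation of $GL_n$.

Theorem \ref{thm:main} also recovers the theorem of Drinfeld \cite{Dr} and Kazhdan--Lusztig \cite{KL} at irrational level. For simple $G$ and $\kappa\in\CC\setminus\mathbb{Q}$, the Knizhnik--Zamolodchikov equations built from the operators $\gamma$ of \cite{Da} define a braided category of type $G$. Since $\gamma$ acts on the highest component of $L(\lambda)\otimes L(\lambda)$ by $(\lambda,\lambda)$, its quadratic form is $e^{\pi\sqrt{-1}(\lambda,\lambda)/\kappa}$. This computation alone identifies it with the category of modules for the quantum group.
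\end{remark}

\end{document}
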